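\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cores}{cores}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Nm}{Nm}

\title[Stable rationality with constant Hodge structure]{Stable rationality in families of threefolds with constant Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

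\begin{abstract}
We construct a smooth projective family of complex threefolds with $H^3=0$ in which the stably rational fibers are dense and the very general fiber is not stably rational.
\end{abstract}

\maketitle

\section{Introduction}

The basic examples of smooth families in which rationality properties change carry a nontrivial variation of Hodge structure. The rational fourfolds of Hassett, Pirutka and Tschinkel \cite{HPT} lie along Noether--Lefschetz loci, which is why they are dense. In dimension three, Hassett, Kresch and Tschinkel \cite{HKT} found a family of conic bundles containing stably rational and stably irrational members. By \cite{EGFS} and \cite{TZ}, cubic threefolds form another such family. In both cases the intermediate Jacobian is a varying abelian fivefold, and for cubics it supplies the obstruction.

This suggests that the locus of (stably) rational fibers might be governed by the period map. We show that this fails in a strong sense, in the lowest possible dimension.

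\begin{theo}\label{theo:main}
There is a smooth projective family $\cX\to B$ of complex threefolds over a smooth connected surface such that:
\begin{itemize}
\item $H^3(\cX_b,\bZ)=0$, and $H^*(\cX_b,\bZ)$ is generated by algebraic cycles, for every $b\in B$;
\item the points $b$ for which $\cX_b\times\bP^8$ is rational are dense in the Euclidean topology;
\item the very general fiber is not retract rational, hence not stably rational.
\end{itemize}
\end{theo}

\begin{coro}\label{coro:main}
There is a smooth projective family of complex varieties of dimension $11$ over a connected base, with all integral cohomology of all fibers algebraic, whose rational fibers are dense and whose very general fiber is not stably rational.
\end{coro}

The fibers are explicit conic bundles $X_{\lambda,\mu}$. The parameters $\lambda$ and $\mu$ are the moduli of two elliptic curves that contribute nothing to the cohomology. We prove three things. The stable birational type is unchanged by odd isogenies of either curve. One member is birational to a stably rational threefold of the kind discovered in \cite{BCTSSD}. Finally, if $\lambda\equiv\mu\equiv 7 \pmod{16}$, then a differential form in characteristic $2$ obstructs retract rationality.

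The first step combines the theorem of Tschinkel and Zhang \cite{TZ} with the torsor method of \cite{CTS}, \cite{BCTSSD}. The second uses a case of Donagi's tetragonal construction \cite{Don}. The use of differential forms in positive characteristic goes back to Koll\'ar \cite{Kol} and Totaro \cite{Tot}. Our version, modeled on Kato's refined Swan conductor \cite{Kato}, takes place on the base of the conic bundle and needs no resolution of a degenerate threefold.

Section~\ref{sect:recall} collects facts about surfaces, and Section~\ref{sect:construct} defines the threefolds. The three steps occupy Sections~\ref{sect:isog}, \ref{sect:seed} and~\ref{sect:two}. They are assembled in Section~\ref{sect:proof}. Section~\ref{sect:limit} records what remains open.

\section{Recollections on conic bundle surfaces}\label{sect:recall}

We use two rationality theorems, valid over any field $k$ of characteristic zero.

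\begin{theo}[\cite{BCTSSD}]\label{theo:BCTSSD}
Let $f\in k[x]$ be a cubic with Galois group $\mathfrak S_3$ and discriminant $d$, and let $V$ be the surface $y^2-dz^2=f(x)$. Then $V\times\bP^3$ is $k$-rational.
\end{theo}

\begin{theo}[\cite{TZ}]\label{theo:TZ}
A universal torsor over a smooth quartic del Pezzo surface is $k$-rational if it has a $k$-point.
\end{theo}

A quaternion class in the Brauer group of a function field determines a conic bundle, up to birational equivalence. For $k=\bC(\tau)$ we have $\Br(k)=0$. By Faddeev's exact sequence \cite[\S6.4]{GS}, a class in $\Br(k(\bP^1))$ is then determined by its residues at closed points of $\bP^1_k$, and one rational point may be omitted.

\begin{lemm}\label{lemm:tetra}
Let $k=\bC(\tau)$ and $d\in k^\times$. Let $Z\subset\bP^2_k$ be a closed point of degree $4$ not lying on a line, and $\Pi\simeq \bP^1_k$ the pencil of conics through $Z$. Suppose that the singular conics form a closed point $C\in\Pi$ of degree $3$, and that their components are defined by adjoining $\sqrt s$, with $s\in k(C)^\times$. For $K\in\Pi(k)$, the following have birational total spaces:
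\begin{itemize}
\item the conic bundle over $K$ ramified only at $Z$, with residue $d$;
\item the conic bundle over $\Pi$ ramified only at $K$ and $C$, with residues $d$ and $ds$.
\end{itemize}
\end{lemm}

\begin{proof}
By Tsen's theorem we may take $K=\{W=Y^2\}$, with $Z$ cut out on $K$ by
$$G(Y)=(Y^2-e_1)^2-8eY-4e_2.$$
Put $\Phi=XY^2+2eY+X^2-e_1X+e_2$. The members of $\Pi$ are
$$(W-e_1+2X)^2=4\Phi,$$
with $K$ at $X=\infty$. The singular ones are given by
$$f(X)=X^3-e_1X^2+e_2X-e^2=0,$$
and $s=X$ modulo squares. The discriminants of $\Phi$ with respect to $X$ and $Y$ are $G$ and $-4f$. So the surface $z^2=d\,\Phi$ is a conic bundle over the $Y$-line with class $(d,G)$, and over the $X$-line with class $(dX,f)$. These classes have the stated residues.
\end{proof}

\section{Construction of the threefolds}\label{sect:construct}

Let $\iota$ be the involution $(x,t)\mapsto(-x,-t)$ of $\bP^1\times\bP^1$, and $F=\bC(x,t)^\iota$. For $\lambda,\mu\notin\{0,\pm1\}$ put
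\begin{equation}\label{eqn:alpha}
M=\frac{x-\lambda}{x-1},\qquad N=\frac{t-\mu}{t-1},\qquad
\alpha=\cores_{\bC(x,t)/F}(M,N)\in\Br(F).
\end{equation}
Since $F$ is a $C_2$-field, $\alpha$ is a quaternion class. We write $X_{\lambda,\mu}$ for the corresponding conic bundle.

The class $(M,N)$ ramifies along the four lines $x=\lambda$, $x=1$, $t=\mu$, $t=1$. Any other divisorial valuation at which it ramifies is centered at an intersection point of two of them. The images of the lines in $(\bP^1\times\bP^1)/\iota$ are smooth rational curves in the smooth locus. Each of the first two meets each of the last two transversally in two points, of which exactly one comes from an intersection point of the four lines. Let $Y$ be obtained by blowing up the other four points and resolving the quotient singularities.

The ramification divisor $\Delta\subset Y$ of $\alpha$ is then a cycle of four rational curves. The residue on each is the double cover branched at its two nodes. Hence we may take $X_{\lambda,\mu}$ to be a standard conic bundle over $Y$ with discriminant $\Delta$ \cite{AM}, \cite[Thm.~5.7]{Sar}.

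\begin{prop}\label{prop:coh}
For $X=X_{\lambda,\mu}$ we have $H^3(X,\bZ)=0$, and all integral cohomology of $X$ is algebraic.
\end{prop}

\begin{proof}
The fibers of $X\to Y$ have Euler characteristic $2$, except over the smooth locus of $\Delta$, which is four copies of $\bC^\times$. Thus $e(X)=2e(Y)$. Since $b_2(X)=b_2(Y)+1$, we get $b_3(X)=0$.

For a standard conic bundle over a rational surface whose discriminant has $c\ge1$ connected components, the torsion of $H^3(X,\bZ)$ is $(\bZ/2)^{c-1}$ \cite{AM}, \cite{Zag}. Here $c=1$. The group $H^2$ is algebraic by the Lefschetz theorem, and $H^4$ by \cite{Voi}.
\end{proof}

\section{Invariance under isogenies}\label{sect:isog}

\begin{prop}\label{prop:isog}
For each $(\lambda,\mu)$, the pairs $(\lambda',\mu')$ such that $X_{\lambda',\mu'}\times\bP^8$ is birational to $X_{\lambda,\mu}\times\bP^8$ are dense in $\bC^2$.
\end{prop}

By the symmetry of \eqref{eqn:alpha}, it suffices to vary $\lambda$ with $\mu$ fixed.

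\subsection{The elliptic curves}
Let $E_\lambda$ be the curve $y^2=(x^2-\lambda^2)(x^2-1)$, with origin over $x=1$. An isogeny $E_\lambda\to E'$ of odd degree induces a map $\varphi:\bP^1\to\bP^1$ of the quotients by $\pm1$.

Translation by the $2$-torsion point over $x=-1$ acts on the source as $x\mapsto -x$. Choose the coordinate on the target so that the image of this point acts in the same way, and so that $\varphi(0)=0$ and $\varphi(1)=1$. Then $E'=E_{\lambda'}$ with $\lambda'=\varphi(\lambda)$. Moreover $\varphi$ is an odd function, its denominator $q$ is an even polynomial, and
\begin{equation}\label{eqn:lattes}
\varphi(x)-\varphi(e)=(x-e)\,g_e(x)^2/q(x),\qquad g_e\in\bC[x],\quad e\in\{\lambda,1\}.
\end{equation}
The dual isogeny gives a map in the opposite direction with the same properties.

These $\lambda'$, together with their inverses, are dense in $\bC$. Indeed, a period $z$ may be replaced by $(mz+2j)/n$ with $m,n>0$ odd and $j\in \bZ$, respecting the labeling of the $2$-torsion, and the cross-ratio of the branch points is $((1-\lambda')/(1+\lambda'))^2$. The substitution $x\mapsto1/x$ shows that $X_{1/\lambda',\mu}$ is birational to $X_{\lambda',\mu}$. So it remains to compare $X_{\lambda,\mu}$ with $X_{\lambda',\mu}$.

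\subsection{The del Pezzo surfaces}
Put $k=\bC(t^2)$ and $w=xt$, so that $F=k(w)$. Let $S\to\bP^1_k$ be a relatively minimal conic bundle with class $\alpha$. It has four degenerate geometric fibers, at $w=\theta$, where
$$\theta=(\lambda t,t)\in A=\bC(t)\times\bC(t).$$
The residue there is $\rho=(N,N)\in A^\times$. Define $S'$, $w'$, $\theta'$ in the same way from $\lambda'$; the residue $\rho$ is unchanged.

We claim that $S$, and likewise $S'$, is a quartic del Pezzo surface. If distinct geometric sections $\sigma,\sigma'$ meet different components of exactly $j$ fibers, then $(\sigma-\sigma')^2=-j$. If both have self-intersection $\le-2$, this forces $j=4$. So there are at most two such sections.

If there were any, a quadratic extension of $k$ would split $\alpha$. Then $N$ would lie in $k^\times\bC(t)^{\times2}$. This is false, because its norm $(t^2-\mu^2)/(t^2-1)$ is not a square in $k$. So the least self-intersection of a section is $-1$. Contract such a section and the four fiber components missing it. This presents $S_{\bar k}$ as the blow-up of five distinct points of $\bP^2$, no three collinear, and proves the claim.

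\subsection{The torsors}
Let $U\subset S$ be the complement of the degenerate fibers and the fiber at infinity, and similarly for $U'\subset S'$. Write $\Nm$ for the norm from $A[\sqrt\rho]$ to $A$. For a field $L\supset k$ and $P\in U(L)$, consider
$$\cT_P=\{\,w-\theta=\kappa\,(w(P)-\theta)\Nm(z)\,\}\subset \big(U\times\bG_m\times R_{A[\sqrt\rho]/k}\bG_m\big)_L,$$
where $\kappa$ and $z$ are the coordinates on the last two factors.

By the local description of torsors \cite[Thm.~2.3.1, \S2.6]{CTS}, this is the restriction to $U$ of the torsor, trivial at $P$, whose type is the sublattice of $\Pic(S_{\bar k})$ spanned by components of fibers. This sublattice has rank $5$, with quotient $\bZ$. Thus $\cT_P\times\bP^1$ is birational to the universal torsor trivial at $P$. By Theorem~\ref{theo:TZ} it is $L$-rational, of dimension $8$.

Now let
$$\cT=\{\,w'-\theta'=\kappa\,(w-\theta)\Nm(z)\,\},$$
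a torsor over $U\times U'$ under a torus. Take $L=k(S)$. By \eqref{eqn:lattes}, the map $w\mapsto t\varphi(w/t)$, which is defined over $k$, pulls the class of $S'$ back to $\alpha$. Hence there is a point $P'\in U'(L)$ with $w'(P')=t\varphi(w/t)$.

Again by \eqref{eqn:lattes}, the ratio $(w'(P')-\theta')/(w-\theta)$ is the scalar $q(w/t)^{-1}\in L$ times a square in $A\otimes L$. Squares are norms, so the generic fiber of $\cT\to U$ is isomorphic to $\cT_{P'}$. Therefore $\cT\times\bP^1$ is birational to $S\times\bP^8$. The dual isogeny shows that it is also birational to $S'\times\bP^8$. This proves Proposition~\ref{prop:isog}. \qed

\section{A stably rational member}\label{sect:seed}

\begin{prop}\label{prop:seed}
There is a pair $(\lambda,\mu)$ for which $X_{\lambda,\mu}\times\bP^3$ is rational.
\end{prop}

We choose a pencil of rational curves on $Y$ and use Lemma~\ref{lemm:tetra} to pass to a different conic bundle, over $\bP^2$. A pencil of lines in this plane will give a surface as in Theorem~\ref{theo:BCTSSD}.

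\subsection{A pencil on $Y$}
Call $s_1,\dots,s_4\in\bC\setminus\{0,1\}$ \emph{admissible} if they are distinct, if
\begin{equation}\label{eqn:adm}
s_3s_4=-s_1s_2,\qquad (1-s_3)(1-s_4)=(1-s_1)(1-s_2),
\end{equation}
and if the fibers through $s_3$ and $s_4$ of
$$h(s)=\frac{(s-s_1)(s-s_2)^2}{s(s-1)}$$
are distinct and reduced. For $j=3,4$, the other two points in the fiber through $s_j$ form the \emph{residual pair} of $s_j$. Put
$$\lambda=s_3/s_1,\qquad \mu=-s_3/s_2.$$
By distinctness and \eqref{eqn:adm}, these differ from $0,\pm1$.

\begin{lemm}\label{lemm:pencil}
We can write $F=\bC(\tau,\zeta)$ so that, on the $\zeta$-line over $\bC(\tau)$, the class $\alpha$ ramifies exactly at:
\begin{itemize}
\item the point $\zeta=0$, with residue $\tau$;
\item a point $C$ with field $\bC(s)$, in which $\tau$ is a constant multiple of $h(s)$, with residue $\tau s$.
\end{itemize}
The function $\zeta|_C\in\bC(s)$ has degree $2$. It vanishes at $s_3$ and $s_4$, and each residual pair is one of its fibers.
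\end{lemm}

\begin{proof}
Put $c=\mu$, $b=c+1$, $a=\lambda b$. After rescaling $x$ and changing the sign of $t$, we have $M=(x-a)/(x-b)$ and $N=(t+c)/(t+1)$. Put $\gamma=c/(a+b)$ and
$$\tau=\frac{(t^2-c^2)(x-bt)^2}{(t^2-1)\big(t^2-xt+c+\gamma(x^2-b^2)\big)},\qquad
\xi=\frac{t(x-bt)}{t^2-1}.$$
Then $F=\bC(t^2,\xi)$, and
$$\tau=\frac{(t^2-c^2)\,\xi^2}{t^2\big(\gamma(\xi+b)^2-\xi-c\big)-\gamma\xi^2}$$
is fractional linear in $t^2$. So $F=\bC(\tau,\xi)$.

As a map to $\bP^1$, $\tau$ is constant on $t=-c$ and on $t=-1$, and it is regular at the four points where these lines meet $x=a$ and $x=b$. Hence the only ramified valuations on which $\tau$ is nonconstant are $x=a$ and $x=b$. Both have residue $N$.

On $x=b$ we have $\tau=b^2N$ and $\xi=\xi_0(\tau)$, where
$$\xi_0(\tau)=\frac{\tau-b^2c}{b(c-1)}.$$
On $x=a$, put
$$\delta=(t^2-1)(t-a+c),\qquad n=(ac-b)t+a-bc,\qquad R=t^2-at+c.$$
Direct expansion gives
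\begin{gather*}
\tau=\frac{(t+c)(a-bt)^2}{\delta},\qquad
\xi-\xi_0(\tau)=\frac{c(b-a)}{b(c-1)}\cdot\frac{n}{\delta},\\
\tau-b^2=\frac{ab(c-1)R+(ac-b)n}{\delta},\qquad
\tau-c(a+b)=-\frac{nR}{\delta}.
\end{gather*}
The relations \eqref{eqn:adm} say that $s_4=s_3b/(ac)$ and $2s_3=1+a-c$. It follows that the coordinate $s=s_3(t-1)/(t-a+c)$ takes the values
$$0,\ \infty,\ 1,\ s_1,\ s_2,\ s_3\quad\text{at}\quad t=1,\ a-c,\ -1,\ -c,\ a/b,\ \infty,$$
and the value $s_4$ at the root of $n$. Thus $\tau$ is a multiple of $h(s)$, and $N=\tau s$ modulo squares.

Take $\zeta=(\xi-\xi_0(\tau))/(\tau-b^2)$. On $x=a$, its fibers are the members of the pencil of binary quadratic forms spanned by $n$ and $R$. The displayed identities give the last assertions.
\end{proof}

\subsection{A plane model}
Let $y_1,y_2\in\bC^\times$, $A=y_1+y_2$, $D=y_1y_2$, and
$$G_0=(r-y_1^2)(r-y_2^2)(r-1)^2=r^4-\Sigma_1r^3+\Sigma_2r^2-\Sigma_3r+D^2.$$
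For $m\ne0,\pm D$ put
$$Q_m=r^2-\sigma(m)r+m,\qquad \sigma(m)=\frac{m(\Sigma_3-\Sigma_1m)}{D^2-m^2}.$$
Then $Q_mQ_{D^2/m}=G_0-\tau r^2$, where, with $\nu=m+D^2/m$,
$$\tau=-\frac{(\nu-D^2-1)(\nu-y_1^2-y_2^2)^2}{\nu^2-4D^2}.$$
This is the cubic resolvent of the quartic $G_0-\tau r^2$. It is a constant multiple of $h(s)$ if we set
\begin{equation}\label{eqn:s}
s=\Big(\frac{m-D}{m+D}\Big)^2,\qquad s_1=\Big(\frac{D-1}{D+1}\Big)^2,\qquad s_2=\Big(\frac{y_1-y_2}{y_1+y_2}\Big)^2.
\end{equation}
Thus $\bC(s)$ is the field of definition of a partition of the four roots into pairs, and $\bC(\sqrt s)$ is that of the pairs themselves.

\begin{lemm}\label{lemm:plane}
Suppose that $m_3,m_4$ give values $s_3,s_4$ of $s$ such that $s_1,\dots,s_4$ are admissible. Write $Q_j=Q_{m_j}$, and let $\tau'\in\bC(r)$ be the ratio of two generators of the pencil
\begin{equation}\label{eqn:cubics}
\big\langle (r-m_4)Q_3,\ (r-m_3)Q_4\big\rangle.
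\end{equation}
Then $X_{\lambda,\mu}$ is birational to a conic bundle over $\bP^1_{\bC(\tau')}$ with residue $(r-y_1^2)(r-y_2^2)$ at a point with field $\bC(r)$, which is unramified elsewhere except possibly at one rational point.
\end{lemm}

\begin{proof}
Put $\tau=G_0/r^2$. The quadratics $Q_3,Q_4$ divide distinct reduced fibers of $\tau$, and $m_3\ne m_4$. So $r,Q_3,Q_4$ are linearly independent binary quadratic forms with six distinct zeros. Hence
$$(x_0:x_1:x_2)=(Q_3Q_4:rQ_4:rQ_3)$$
parametrizes a quartic $Z\subset\bP^2$ with three nodes, the Cremona transform of a conic. The nodes come from $\{0,\infty\}$ and the zeros of $Q_3$ and $Q_4$.

\emph{The pencil of conics.} For a quadratic form $\beta(x_1,x_2)$, consider the section $\tau\beta=G_0\,\beta(Q_4,Q_3)$ of $\cO_{\bP^1}(8)$. It descends through the last two nodes, since $\tau$ does. It descends through the first exactly when
$$\beta(1,1)=D^2\beta(m_4,m_3)/(m_3m_4)^2.$$
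As $m_3\neq m_4$, the solutions form a two-dimensional space $\cB$ with no common factor. For $\beta\in\cB$ there is a unique ternary quadratic form $\Gamma_\beta$ with $\Gamma_\beta=\tau\beta$ on $Z$.

Let $k=\bC(\tau)$. The generic point of $Z$ is a point of degree $4$ in $\bP^2_k$. It is not on a line, because $r^2\notin\langle Q_3Q_4,rQ_4,rQ_3\rangle$. The conics through it are the $\Gamma_\beta-\tau\beta$, so $\Pi=\bP(\cB)_k$. The singular ones define a map $\zeta_*$ from the $s$-line to $\bP(\cB)$. Its degree is at most $2$, because $\det(\Gamma_\beta-\tau\beta)$ has degree at most $2$ in $\tau$.

The two points of the residual pair of $s_j$ give the same line pair, namely the lines joining the node $Q_j=0$ to the two other points in its fiber of $\tau$. So the two residual pairs are fibers of $\zeta_*$, and $\deg\zeta_*=2$. A double cover of $\bP^1$ by the $s$-line is determined by two fibers. We may therefore identify $\bP(\cB)$ with the $\zeta$-line so that $\zeta_*=\zeta|_C$. Let $\beta_0$ correspond to $\zeta=0$, and put $\Gamma_0=\Gamma_{\beta_0}$.

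By degree, the zero locus of the determinant in $\bP(\cB)\times\bA^1_\tau$ is exactly the image of the $s$-line. Since $h(s_3),h(s_4)\ne0$, the conic $\Gamma_0=0$ is smooth. It is tangent to $Z$ at the smooth point $o$ given by $r=1$.

\emph{The second conic bundle.} Apply Lemmas~\ref{lemm:tetra} and~\ref{lemm:pencil} with $d=\tau$ and $K=\{\Gamma_0=\tau\beta_0\}$, noting that $k(K)=\bC(\bP^2)$. We find that $X_{\lambda,\mu}$ is birational to the conic bundle over $\bP^2$ with class
$$\alpha'=(\tau,g),\qquad \tau=\Gamma_0/\beta_0,\quad g=(\Gamma_{\beta_1}-\tau\beta_1)/x_0^2,$$
where $\beta_0,\beta_1$ is a basis of $\cB$.

Among the curves in $\bP^2$ on which $\tau$ is nonconstant, $\alpha'$ ramifies only along $Z$, with residue $\tau$. It is unramified along curves where $\tau$ is a constant other than $0,\infty$. Along a line in $\beta_0=0$, write $\alpha'=(\tau,g/\tau)$. There $g/\tau$ restricts to $-\beta_1/x_0^2$, a nonzero square, so the residue is trivial. Thus $\alpha'$ ramifies at most along $Z$ and $\Gamma_0=0$.

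Blow up $o$. These two curves meet the exceptional line in one and the same point. The residue along that line is therefore unramified on $\bA^1$, hence trivial.

Now project from $o$. The conic $\Gamma_0=0$ becomes a section. Since $(r-1)(r-m_j)-Q_j$ is a constant multiple of $r$, the lines through $o$ cut out on $Z$ the pencil \eqref{eqn:cubics}, multiplied by $r-1$.
\end{proof}

\subsection{The choice of parameters}
Choose $\epsilon$ with $\epsilon^2=-(7+8i)/(7+5i)$, and put
$$y_1=\epsilon/2,\qquad y_2=-5\epsilon/4,\qquad \kappa=-8\epsilon/5,\qquad J=\kappa^2D^2.$$
Let $m_3,m_4$ be the roots of
$$q(m)=m^2-\big(\kappa A(D+1)-D(\kappa^2+1)\big)m+J.$$
We have
$$q(-D)=\kappa AD(D+1),\qquad q(D)=i\kappa(y_1-y_2)D(D-1),$$
the second by the choice of $\epsilon$. From \eqref{eqn:s},
$$s_3s_4=\frac{q(D)^2}{q(-D)^2},\qquad (1-s_3)(1-s_4)=\frac{16D^2J}{q(-D)^2}.$$
The relations \eqref{eqn:adm} follow.

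The other conditions of admissibility are open, and we check them modulo the prime $(13,i-5)$. There $\epsilon^2=3$ and $(y_1^2,y_2^2,D)=(4,12,3)$, so $s_1=10$ and $s_2=4$. The values $s_3,s_4$ are the roots of $s^2+s-1$, which is irreducible over $\bF_{13}$. At these roots $h=(3-s)/(1-2s)$, which lies in $\bF_{13^2}\setminus\bF_{13}$. The critical points of $h$ are $s_2$ and the roots of $s^3+2s^2-5s+1$, which is also irreducible. So $h(s_3)$ and $h(s_4)$ are distinct and are not critical values. Lemma~\ref{lemm:plane} applies.

We claim that the pencil \eqref{eqn:cubics} is spanned by
$$G_+=(r-y_1^2)(r-\kappa y_2)^2,\qquad G_-=(r-y_2^2)(r-\kappa y_1)^2.$$
The monic members of $\langle G_+,G_-\rangle$ are the cubics $r^3-c_1r^2+c_2r-J$ with $Uc_2-Vc_1=W$, where
$$U=2\kappa-A,\quad V=\kappa(\kappa A-2D),\quad W=\kappa^2A(6D-A^2)-2\kappa D(\kappa^2+D).$$
For the cubic $(r-J/m)Q_m$ we have $c_1=\sigma(m)+J/m$ and $c_2=m+\sigma(m)J/m$. Substituting $\Sigma_1=A^2-2D+2$ and $\Sigma_3=A^2-2D+2D^2$ gives the polynomial identity in $A,D,\kappa,m$
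$$m(D^2-m^2)(Uc_2-Vc_1-W)=q(m)\,(-Um^2+Hm-D^2V),$$
where $H=\kappa(D-1)(2D-A^2)+AD(\kappa^2-1)$. Since $m_3m_4=J$, the claim follows.

In the coordinate $u=r/\epsilon^2$ we may thus take
$$\tau'=\frac{G_+}{G_-}=\frac{(u-\frac14)(u-2)^2}{(u-\frac{25}{16})(u+\frac45)^2}.$$
The numerator and denominator each differ from $(u-1)^3$ by a multiple of $u(5u-8)$. So $\tau'$ is totally ramified at $u=1$ and simply ramified over $0$ and $\infty$. There is no further ramification. Hence the cubic extension $\bC(r)/\bC(\tau')$ has Galois group $\mathfrak S_3$ and discriminant $\tau'$ modulo squares.

The residue $(r-y_1^2)(r-y_2^2)$ is also $\tau'$ modulo squares. Place the rational point of Lemma~\ref{lemm:plane} at infinity, and let $f$ be the minimal polynomial of the point of degree three. Then the Brauer class is $(\tau',f)$, and $X_{\lambda,\mu}$ is birational to the total space of the surface $y^2-\tau'z^2=f$ over $\bC(\tau')$. Theorem~\ref{theo:BCTSSD} now gives Proposition~\ref{prop:seed}. \qed

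\section{Reduction modulo two}\label{sect:two}

The definition of $X_{\lambda,\mu}$ makes sense over any algebraically closed field of characteristic zero.

\begin{prop}\label{prop:two}
Let $\lambda,\mu\in\overline{\bQ}_2$ satisfy $|\lambda+1|=|\mu+1|=|8|$. Then $X_{\lambda,\mu}$ is not retract rational over $\overline\bQ_2$.
\end{prop}

Let $K$ be a finite extension of $\bQ_2$ containing $\lambda$ and $\mu$, with residue field $k$. In this section $F=K(x,t)^\iota$.

\subsection{Reduction of the Brauer class}
Put $x=2\xi-1$ and $t=2\eta-1$, and give $K(\xi,\eta)$ the Gauss valuation. The functions
$$P=\xi^2-\xi=\frac{x^2-1}4,\qquad Q=\eta^2-\eta=\frac{t^2-1}4,\qquad \Sigma=\frac{1-xt}2$$
are invariant, and $F=K(P,\Sigma)$. On the residue field, $\iota$ adds $1$ to both $\xi$ and $\eta$, and $\Sigma=\xi+\eta$. So the induced valuation on $F$ is that of the special fiber of $\bP^2_{\cO_K}$, with affine coordinates $P,\Sigma$. Put $p=1/P$ and $q=1/Q$. The residue field is
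\begin{equation}\label{eqn:F0}
F_0=k(p,q,\Sigma),\qquad \Sigma^2+\Sigma=\frac1p+\frac1q.
\end{equation}

Write $M',N'$ for the conjugates of $M,N$ under $\iota$. By hypothesis,
$$MM'=1+4ap,\qquad NN'=1+4bq,\qquad a,b\in\cO_K^\times.$$
We have $fM+gN=1$, where $f,g\in F$ are given by
\begin{gather*}
f=\frac{(\mu-1)t(x^2-1)}G,\qquad g=\frac{(1-\lambda)x(t^2-1)}G,\\
G=(\mu-1)t(x^2-\lambda)-(\lambda-1)x(t^2-\mu).
\end{gather*}
Corestricting the Steinberg relation $(fM,gN)=0$ gives
\begin{equation}\label{eqn:symbols}
\alpha=(1+4ap,\,g)+(1+4bq,\,f).
\end{equation}
Modulo $16$ we have $G\equiv8(\xi+\eta+P+Q)\equiv 8\Sigma^2$. So $f$ and $g$ are units with residues $P/\Sigma^2$ and $Q/\Sigma^2$. Hence $\alpha$ extends over the valuation ring, and its reduction is the sum of Artin--Schreier symbols
$$\alpha_0=[ap,q)+[bq,p)\in\Br(F_0).$$

\subsection{A differential form}
Let $\omega=\dlog p\wedge\dlog q\in\Omega^2_{F_0/k}$. It is nonzero, since $F_0$ is separable over $k(p,q)$. Let $L$ be a finitely generated extension of $k$. For $y\in\bP^2_k(L)$, define $I(y)\in\Omega^2_{L/k}$ to be $y^*\omega$ if $y$ maps to the generic point of $\bP^2_k$, and $0$ otherwise.

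\begin{lemm}\label{lemm:form}
Let $\phi:\bP^1_L\to\bP^2_k$ be a $k$-morphism. If $\phi$ is dominant, assume that $\phi^*\alpha_0=0$. Then $I\circ\phi$ is constant on $\bP^1(L)$.
\end{lemm}

\begin{proof}
If $\phi$ is not dominant then $I\circ\phi=0$. Otherwise view $F_0$ as a subfield of $E=L(\bP^1)$. Let $v$ be the valuation of a closed point of $\bP^1_L$. We show that $\omega$ is regular at this point, and that it restricts to zero there if $v$ is nontrivial on $F_0$. This suffices, because $H^0(\bP^1_L,\Omega^2_{\bP^1_L/k})=\Omega^2_{L/k}$.

Let $\pi$ be a uniformizer, and write $\Omega^j_{\log}$ for the $j$-forms over $k$ on the local ring with logarithmic poles along $\pi=0$. Forms in $\pi\Omega^2_{\log}$ are regular and restrict to zero. There are three cases.

\emph{Case 1}: $v(p)=v(q)=0$. Then $\omega$ is regular. If $v$ is nontrivial on $F_0$, the residues of $p$ and $q$ are algebraically dependent over the perfect field $k$, so $\omega$ restricts to zero.

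\emph{Case 2}: $v(p),v(q)\ge0$, not both zero. By symmetry assume $v(q)\ge v(p)$. From \eqref{eqn:F0} we get $v(\Sigma)\ge-v(q)/2$ and
$$\omega=q\Sigma\,\dlog p\wedge\dlog\Sigma\in\pi\Omega^2_{\log}.$$

\emph{Case 3}: $n=-\min(v(p),v(q))>0$. The class $\alpha_0$ is represented by
$$\theta=ap\dlog q+bq\dlog p\in\pi^{-n}\Omega^1_{\log},\qquad d\theta=(ap+bq)\,\omega.$$
The $2$-torsion of $\Br(E)$ is the cokernel of $\mathrm C^{-1}-1:\Omega^1_E\to\Omega^1_E/dE$, where $\mathrm C$ is the Cartier operator \cite[Thm.~9.2.4]{GS}. Since $\alpha_0$ vanishes over $E$, there is a $\chi\in\Omega^1_E$ such that $\theta+\chi$ is closed and $\mathrm C(\theta+\chi)=\chi$.

Expansion in a $2$-basis of the local ring containing $\pi$ shows that $\mathrm C$ sends closed forms in $\pi^{-m}\Omega^1_{\log}$ into $\pi^{-\lfloor m/2\rfloor}\Omega^1_{\log}$. So $\chi$ cannot have logarithmic pole order $m\ge n$. Therefore
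$$(ap+bq)\,\omega=d\chi\in\pi^{1-n}\Omega^2_{\log}.$$
If $v(ap+bq)=-n$, this gives $\omega\in\pi\Omega^2_{\log}$. If not, then $q/p$ is congruent modulo $\pi$ to the constant $a/b\in k^\times$. In that case $\dlog(q/p)\in\pi\Omega^1_{\log}$, and again $\omega=\dlog p\wedge\dlog(q/p)\in\pi\Omega^2_{\log}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:two}}
Suppose that $X_{\lambda,\mu}$ is retract rational. After enlarging $K$, we have a smooth projective retract rational $K$-variety $X$ with a $K$-point $x_0$ and a morphism $X\to\bP^2_K$ whose generic fiber is the conic of $\alpha$. Over every extension of $K$, any two rational points of $X$ are joined by a chain of rational curves \cite[Thm.~2.3.6, Cor.~2.4.4]{AsM}.

Let $F'=F(\sqrt{1+4ap},\sqrt{1+4bq})$, with a valuation ring $\cO'$ extending that of $F$. The extension is unramified, so the residue field $L$ is finite and separable over $F_0$. For $x\in X(F')$, let $I(x)$ be the value of $I$ at the specialization of the image of $x$ in $\bP^2$. Clearly $I(x_0)=0$. By \eqref{eqn:symbols}, $F'$ splits $\alpha$, so there is a point $x_1\in X(F')$ over the generic point of $\bP^2_K$. It has $I(x_1)=\omega\ne0$.

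We reach a contradiction by showing that $I$ takes equal values at $0$ and $\infty$ for every morphism $\bP^1_{F'}\to X$. Resolve the induced rational map $\bP^1_{\cO'}\dashrightarrow\bP^2_{\cO_K}$ by blowing up closed points. The specializations of $0$ and $\infty$ are joined by a chain of components isomorphic to $\bP^1_L$, meeting at $L$-points.

Suppose that one of these components dominates $\bP^2_k$. Its local ring then dominates the valuation ring of $F$. The curve $\bP^1_{F'}$ thus dominates $\bP^2_K$, and it lifts to $X$, so $\alpha$ vanishes over $F'(\bP^1)$. The Brauer group of a discrete valuation ring injects into that of its fraction field, so $\alpha_0$ vanishes on the component. Hence Lemma~\ref{lemm:form} applies to every component of the chain. \qed

\section{Proof of Theorem~\ref{theo:main}}\label{sect:proof}

Carry out the construction of Section~\ref{sect:construct} over an algebraic closure of $\bC(\lambda,\mu)$, and spread it out. We obtain a smooth connected surface $B$, an \'etale morphism $B\to\bA^2$, and a smooth projective family $\cX\to B$ whose fiber at a point over $(\lambda,\mu)$ is a standard conic bundle $X_{\lambda,\mu}$.

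The first assertion is Proposition~\ref{prop:coh}. The second follows from Propositions~\ref{prop:isog} and~\ref{prop:seed}, since $B\to\bA^2$ is open in the Euclidean topology.

For the third, let $\lambda,\mu\in\bC$ be algebraically independent over $\bQ$. There is a field isomorphism $\bC\simeq\overline\bQ_2$ carrying both into $7+16\bZ_2$. By Proposition~\ref{prop:two}, $X_{\lambda,\mu}$ is not retract rational.

Corollary~\ref{coro:main} follows by taking the family $\cX\times\bP^8\to B$. \qed

\section{Limitations}\label{sect:limit}

We have not settled whether rationality itself is a deformation invariant of smooth projective threefolds. Our family cannot give a counterexample. We have $2K_Y+\Delta\sim0$, so the recent proof of Shokurov's conjecture \cite{CKPZ} implies that every $X_{\lambda,\mu}$ is irrational.

Nor have we determined the stably rational locus. It is dense and invariant under odd isogenies in each variable. It omits every pair $(\lambda,\mu)$ that satisfies the hypothesis of Proposition~\ref{prop:two} for some embedding into $\overline\bQ_2$, for instance $(7,7)$. Whatever its exact description, it cannot be read from the Hodge structures of the fibers.

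\end{document}
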